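\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,top=3cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Set-up}
\newtheorem{cons}[thm]{Construction}
\newcommand{\id}{\operatorname{id}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Superpolynomial lower bound for Hilbert numbers]{A superpolynomial lower bound for the Hilbert numbers of planar polynomial vector fields}
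\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{34C07, 34C05, 37C27}
\keywords{Hilbert's sixteenth problem, Smale's thirteenth problem, Hilbert number, limit cycles, exponential sums}

\begin{abstract}
We prove that, for all large $D$, some real planar polynomial vector field of degree at most $D$ has at least $D^{\frac1{14}\sqrt{\log D/\log\log D}}$ hyperbolic limit cycles. No power of the degree therefore bounds the Hilbert numbers, and Smale's 13th problem has a negative answer.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In the second part of his 16th problem, Hilbert \cite{Hil02} asked how many limit cycles a real planar polynomial vector field of given degree can have; the history is told in \cite{Ily02}. Write $H(D)\in\mathbb N\cup\{\infty\}$ for the supremum of this number over all fields of degree at most $D$. Smale \cite[Problem~13]{Sma98} asked whether there is a universal constant $q$ with $H(D)\le D^q$. We show that there is none.

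\begin{thm}\label{thm:main}
Let $m\ge2$ and $B\ge m^m$ be integers. Then there exists a real planar polynomial vector field of degree at most $B^{7m+29}$ with at least
\[
B^{m^2}-1
\]
hyperbolic limit cycles. The origin is the only equilibrium of this field, and all these cycles surround it.
\end{thm}

\begin{cor}\label{cor:asymptotic}
For every sufficiently large integer $D$,
\[
H(D)\ \ge\ D^{\frac1{14}\sqrt{\log D/\log\log D}},
\]
even if only hyperbolic limit cycles in a single nest are counted. In particular $H(D)/D^q\to\infty$ for every real $q$.
\end{cor}

\emph{Previous lower bounds.} The order $D^2\log D$ is due to Christopher and Lloyd \cite{CL95}, with better constants in \cite{IS00,HL12}. Qin and Sun \cite{QS26} gained a second logarithm. Liu, Qin and Sun \cite{LQS26} passed the exponent $2$ by proving $H(D)=\Omega(D^{2.221004})$. The best earlier bound known to us is Lundberg's $H(D)\ge\lfloor D/12\rfloor^4$ for $D\ge24$ \cite{Lun26}. It refutes the cubic upper bound conjectured by Lloyd \cite{Llo88} and leaves room for the quartic one suggested by Gasull \cite{Gas24}, which Corollary~\ref{cor:asymptotic} excludes. Our gain is asymptotic: the ratio $m^2/(7m+29)$ exceeds $4$ only from $m=32$ on.

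In the other direction, the finiteness of $H(D)$ is announced in \cite{OAI26}, and a polynomial bound for the zeros of Abelian integrals in \cite{Abe26}. We use neither. We do not determine the true order of growth of $H(D)$, and we prove nothing about the Li\'enard equations that Smale singled out as a special case.

\emph{Idea of the proof.} We keep the three-part plan of \cite{LQS26}: a template function with many sign changes, a compiler that produces a composition of one-dimensional maps with many fixed points, and a planar host that realizes this composition as a return map. Each part is built anew, and no result of \cite{LQS26} is needed.

The template is an exponential sum in a real variable $s$. It is given by a formula of size $B^{O(m)}$, and its dominant term encodes $m^2$ digits of $s$, each with $B$ possible values. To extract the $n$th digit from $s$ one has to subtract all earlier digits. Nesting these extractions directly would cost a factor $B$ for every digit. We store the digits a second time in $m$ auxiliary real numbers, one for each residue class of $n$ modulo $m$. To extract the $n$th digit from its auxiliary number, one needs only the digits $n-m,n-2m,\dots$. If the two kinds of extraction alternate, the index drops by more than $m$ every two steps, so the nesting has depth at most $2m$. The auxiliary numbers are never computed. They are the Lagrange multipliers of $m$ linear constraints, which are imposed all at once by interpolation, at a cost $B^{O(m)}$ (Propositions~\ref{prop:minimum} and~\ref{prop:size}).

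The compiler turns sums into compositions and products into commutators of flows on the line, and then replaces these flows by flows of cubic polynomials (Proposition~\ref{prop:chain} and Lemma~\ref{lem:cubic}). The host is a rotation which almost stops on $n$ lines through the origin. While an orbit crosses one of these lines, its squared radius follows one of $n$ prescribed cubic flows (Lemma~\ref{lem:return}). The degree of the field is linear in the size of the formula.

Several of these devices have earlier sources. Parametric minimization problems with superpolynomially many breakpoints go back to Carstensen \cite{Car83}; see also \cite{MS01}. Their relation to real zeros of sparse expressions is studied in \cite{KPTT15,Hru20}. Extracting a coefficient by interpolation is Ben-Or's trick, see \cite{SW01}, and reusing occupied registers is the theme of catalytic computation \cite{BCK14}. Evaluating formulas by commutators is the method of \cite{Bar89,BC92}. Slowing down a rotation in order to concentrate a perturbation is used in \cite{GPT08,DMT25,Lun26}. Closest to our template is the recent preprint \cite{Tau26}, which announces a disproof of the $\tau$-conjecture for Newton polygons and of Koiran's real $\tau$-conjecture \cite{Koi11}. We therefore claim no priority for the qualitative fact that small formulas can have superpolynomially many real zeros. Our proof does not rely on \cite{Tau26}; see Remark~\ref{rem:tau}.

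\emph{Structure.} In Section~\ref{sec:frame} we fix the terminology, state the three ingredients, and deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:asymptotic} from them. The template is constructed in Section~\ref{sec:template}, the compiler in Section~\ref{sec:compiler}, and the host in Section~\ref{sec:host}.

\section{Reduction to three theorems}\label{sec:frame}

\subsection{Limit cycles and alternation}

\begin{defn}\label{defn:cycle}
The \emph{degree} of a planar polynomial vector field is the larger of the total degrees of its two components. A \emph{limit cycle} is an isolated nonconstant periodic orbit. A nonconstant periodic orbit is a \emph{hyperbolic limit cycle} if its Poincar\'e map has derivative $\ne1$ at the corresponding fixed point. Such an orbit is isolated.
\end{defn}

\begin{defn}\label{defn:alt}
A real function $f$ \emph{alternates} at the points $s_0<\dots<s_Z$ if it is defined at these points and $(-1)^jf(s_j)>0$ for $0\le j\le Z$.
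\end{defn}

\subsection{Formulas and cubic words}

\begin{defn}\label{defn:formula}
Let $\cE(1)\subset\cE(2)\subset\cdots$ be the smallest increasing sequence of sets of functions of $s\in\Rr$ with the following properties.
\begin{enumerate}
\item $ce^{as}\in\cE(1)$ for all $a,c\in\Rr$.
\item If $f_1\in\cE(N_1)$ and $f_2\in\cE(N_2)$, then $f_1+f_2\in\cE(N_1+N_2)$ and $f_1f_2\in\cE(4N_1+4N_2)$.
\end{enumerate}
\end{defn}

Thus an element of $\cE(N)$ is of the form $ce^{as}$, or $f_1+f_2$ with $N_1+N_2\le N$, or $f_1f_2$ with $4N_1+4N_2\le N$, where $f_i\in\cE(N_i)$. The sizes of the constants $a$ and $c$ play no role.

\begin{lem}\label{lem:product}
Let $a,c\in\Rr$ and $N,q\in\mathbb N^+$.
\begin{enumerate}
\item If $f\in\cE(N)$, then $ce^{as}f\in\cE(N)$.
\item If $0\le r\le q$ and $f_1,\dots,f_r\in\cE(N)$, then $ce^{as}f_1\cdots f_r\in\cE(8q^3N)$.
\end{enumerate}
\end{lem}

\begin{proof}
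(1) Use induction on $N$, multiplying both terms of a sum, or one factor of a product, by $ce^{as}$.

(2) Choose an integer $p\ge0$ with $q\le2^p<2q$, and append factors $1$ to $f_1,\dots,f_r$ until there are $2^p$ factors. By induction on $p$, a product of $2^p$ elements of $\cE(N)$ lies in $\cE(8^pN)$. Now use $8^p<8q^3$ and (1).
\end{proof}

\begin{defn}\label{defn:word}
A \emph{word} is a list $W=(\phi_1,\dots,\phi_n)$ of real polynomials of degree at most $3$ in one variable. Its length is $|W|:=n$. It acts as the partially defined map $W:=\varphi_n\circ\dots\circ\varphi_1$, where $\varphi_i$ is the time-one map of the equation $y'=\phi_i(y)$.
\end{defn}

Solutions of a scalar equation do not cross. Hence the domain of a word is an open interval, possibly empty, on which the word is continuous and strictly increasing.

\subsection{The three ingredients}

\begin{thm}\label{thm:template}
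Let $m\ge2$ and $B\ge m^m$ be integers. Then some $F\in\cE(B^{7m+27})$ alternates at $B^{m^2}$ points.
\end{thm}

\begin{thm}\label{thm:compiler}
Let $F\in\cE(N)$ alternate at $s_0<\dots<s_Z$. Then there exists a word $W$ with $|W|\le5N$ such that $W-\id$ alternates at the same points.
\end{thm}

\begin{thm}\label{thm:host}
Let $W$ be a word such that $W-\id$ alternates at $s_0<\dots<s_Z$, where $Z\ge1$. Then there exists a real planar polynomial vector field of degree at most $2|W|+5$ whose only equilibrium is the origin and which has at least $Z$ hyperbolic limit cycles surrounding the origin.
\end{thm}

\begin{rem}\label{rem:tau}
Let $f\ne0$ be a sum of $k$ products of $r$ real polynomials in one variable with at most $t$ monomials each. The real $\tau$-conjecture asserts that the number of real roots of $f$ is polynomially bounded in $krt$. By Lemma~\ref{lem:product}, $F(s):=f(\pm e^s)$ lies in $\cE(8kr^3t)$. If $F$ has $Z$ distinct zeros, then $F^2-c$ alternates at $2Z+1$ points for small $c>0$. By Theorems~\ref{thm:compiler} and~\ref{thm:host}, a polynomial bound for $H(D)$ would thus imply the real $\tau$-conjecture. Together with these two theorems, the result announced in \cite{Tau26} gives a second route to the negative answer to Smale's question. The formulas of Theorem~\ref{thm:template} are nested more deeply than that conjecture allows.
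\end{rem}

\subsection{Arithmetic}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorems~\ref{thm:template}, \ref{thm:compiler} and~\ref{thm:host} in this order, with $N=B^{7m+27}$ and $Z=B^{m^2}-1$. Since $B\ge4$, the resulting field has degree at most $10N+5\le B^2N=B^{7m+29}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:asymptotic}]
For large $D$ let $m$ be the largest integer with $m^{m(7m+29)}\le D$, and let $B:=m^m$. Theorem~\ref{thm:main} gives a field of degree at most $D$ with a nest of $Z:=m^{m^3}-1$ hyperbolic limit cycles. As $D\to\infty$, the maximality of $m$ gives
\[
\log D\sim7m^2\log m,\qquad\log\log D\sim2\log m .
\]
Consequently
\[
\frac{\log Z}{\log D}\sim\frac m7\sim\frac17\sqrt{\frac27}\,\sqrt{\frac{\log D}{\log\log D}} ,
\]
and $\frac17\sqrt{2/7}>\frac1{14}$.
\end{proof}

\section{The template: forest, multipliers, interpolation}\label{sec:template}

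\subsection{A labelled forest}

\begin{setup}\label{setup:template}
Let $m$ and $B$ be as in Theorem~\ref{thm:template}, and put
\[
d:=m^2,\qquad T:=B^5,\qquad\eps:=\frac1{4(dB+T)} .
\]
In this section $n$ and $k$ range over $\{1,\dots,d\}$, $i$ ranges over $\{1,\dots,m\}$, and $\equiv$ denotes congruence modulo $m$. For an integer $0\le j<B^d$ write $j=\sum_ka_kB^{d-k}$ with digits $a_k\in\{0,\dots,B-1\}$, and put
\[
s_j:=\sum_{k=1}^da_k\eps^k .
\]
Since $\eps<1/B$, we have $s_0<s_1<\dots<s_{B^d-1}$.
\end{setup}

\begin{cons}\label{cons:forest}
We define a finite rooted forest with \emph{roots} $r_1,\dots,r_m$. Every other vertex is a \emph{reader} or a \emph{listener} and has an \emph{index} in $\{1,\dots,d\}$. The children of a vertex are as follows.
\begin{enumerate}
\item The root $r_i$ has one child for each $k\equiv i$, a reader of index $k$.
\item A reader of index $n$ has one child for each $k<n$, a listener of index $k$.
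\item A listener of index $n$ has one child for each $k<n$ with $k\equiv n$, a reader of index $k$.
\end{enumerate}
Distinct vertices have no common child, so many vertices have the same kind and index. We write $v_k$ for the child of $v$ of index $k$, and $u_k$ for the unique reader of index $k$ whose parent is a root. Let $\mathcal L_i$ be the set of all listeners whose index is $\equiv i$.

A \emph{labelling} $x$ assigns a label $x_v\in\{0,\dots,T-1\}$ to each root and a label $x_v\in\{0,\dots,B-1\}$ to each other vertex. Put
\[
\beta_i(x):=\sum_{v\in\mathcal L_i}x_v-x_{r_i},\qquad\sgn(x):=\prod_{k=1}^d(-1)^{B^{d-k}x_{u_k}} .
\]
The labelling is \emph{balanced} if $\beta_i(x)=0$ for all $i$. Its \emph{cost} at $s\in\Rr$ is $C(x,s):=\sum_vC_v$, where
\[
C_v:=\begin{dcases}
-2x_v\sum_{k\equiv i}\eps^{3k+1}x_{v_k}&\text{if }v=r_i,\\
\eps^{3n}x_v^2-2\eps^{2n}x_v\Big(s-\sum_{k<n}\eps^kx_{v_k}\Big)&\text{if $v$ is a reader of index $n$},\\
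\eps^{3n+1}x_v^2+2x_v\sum_{k<n,\ k\equiv n}\eps^{3k+1}x_{v_k}&\text{if $v$ is a listener of index $n$}.
\end{dcases}
\]
\end{cons}

\begin{lem}\label{lem:forest}
In Construction~\ref{cons:forest}:
\begin{enumerate}
\item A root has $m$ children, a reader fewer than $m^2$, and a listener fewer than $m$.
\item For $1\le l\le m$, the grandchildren of a reader of index at most $lm$ are readers of index at most $(l-1)m$.
\item Every labelling satisfies $0\le\sum_{v\in\mathcal L_i}x_v<T$ and $|\beta_i(x)|<T$ for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
Each residue class contains $m$ indices, which gives (1). From a listener to its child the index drops by at least $m$, which gives (2). By induction on $l$, a reader of index at most $lm$ has at most $m^{3l}$ listeners among its descendants. Indeed, the claim is vacuous for $l=0$, and
\[
m^2\big(1+(m-1)m^{3(l-1)}\big)\le m^{3l}\qquad(l\ge1).
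\]
The roots have $m^2$ children in all. So the forest contains at most $m^{3m+2}\le m^{4m}\le B^4$ listeners, and (3) follows.
\end{proof}

\subsection{The cheapest balanced labelling}

\begin{prop}\label{prop:minimum}
Let $0\le j<B^d$. Among the balanced labellings, $C(\cdot,s_j)$ has a unique minimizer $x^j$, and $\sgn(x^j)=(-1)^j$.
\end{prop}

\begin{proof}
Let $a_1,\dots,a_d$ be the digits of $j$. Give each reader and each listener of index $n$ the label $a_n$. By Lemma~\ref{lem:forest}(3), there is exactly one way to label the roots so that the result is balanced. Call this labelling $x^j$. Its sign is $(-1)^j$.

\emph{The multipliers.} Put
\[
\mu_i:=\sum_{k\equiv i}\eps^{3k+1}a_k,\qquad\widetilde C(x):=C(x,s_j)-2\sum_{i=1}^m\mu_i\beta_i(x).
\]
Then $\widetilde C(x)=C(x,s_j)$ for balanced $x$. We have $\widetilde C=\sum_v\widetilde C_v$, where $\widetilde C_v:=C_v+2\mu_ix_v$ for $v=r_i$, $\widetilde C_v:=C_v$ for a reader, and $\widetilde C_v:=C_v-2\mu_ix_v$ for $v\in\mathcal L_i$.

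For a reader or listener $v$ of index $n$, define the error $e_v:=x_v-a_n\in\mathbb Z$, and put
\begin{align*}
\omega_v&:=\eps^{3n},&t_v&:=\sum_{k>n}\eps^{k-n}a_k&&\text{if $v$ is a reader},\\
\omega_v&:=\eps^{3n+1},&t_v&:=\sum_{k>n,\ k\equiv n}\eps^{3(k-n)}a_k&&\text{if $v$ is a listener}.
\end{align*}
In both cases $0\le t_v\le dB\eps$. Substituting the definitions of $s_j$ and $\mu_i$ gives
\begin{equation}\label{eq:reduced}
\widetilde C_v=\begin{dcases}
-2x_v\sum_{k\equiv i}\eps^{3k+1}e_{v_k}&\text{if }v=r_i,\\
\omega_v\big(x_v^2-2x_v(a_n+t_v)\big)+2x_v\sum_{k<n}\eps^{2n+k}e_{v_k}&\text{if $v$ is a reader},\\
\omega_v\big(x_v^2-2x_v(a_n+t_v)\big)+2x_v\sum_{k<n,\ k\equiv n}\eps^{3k+1}e_{v_k}&\text{if $v$ is a listener}.
\end{dcases}
\end{equation}

\emph{Regrouping.} First,
\[
x_v^2-2x_v(a_n+t_v)=e_v^2-2t_ve_v-(a_n^2+2a_nt_v),
\]
and the last bracket does not depend on $x$. Next, each non-root vertex $w$ occurs in exactly one of the sums over $k$ in \eqref{eq:reduced}, namely that of its parent $v$. The coefficient of $e_w$ there has absolute value at most $2T\eps\,\omega_w$. Indeed, if $w$ is a reader of index $k$, this coefficient is $\pm2x_v\eps^{3k+1}=\pm2x_v\eps\,\omega_w$. If $w$ is a listener of index $k$, then $v$ has index $n\ge k+1$, and the coefficient is $2x_v\eps^{2n+k}\le2x_v\eps^{3k+2}=2x_v\eps\,\omega_w$.

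Collecting the terms that belong to each non-root vertex $w$, we obtain
\[
\widetilde C(x)=K+\sum_{w}\omega_w\big(e_w^2+\theta_w(x)\,e_w\big),\qquad|\theta_w(x)|\le2\eps(dB+T)=\tfrac12,
\]
with $K$ independent of $x$. Each bracket vanishes if $e_w=0$. Since $e_w$ is an integer, it is at least $\frac12$ otherwise. Hence $\widetilde C(x)\ge K$, with equality exactly when all errors vanish. The only balanced labelling with this property is $x^j$.
\end{proof}

\subsection{The size of the formula}

For $\Lambda>0$ define
\[
F_\Lambda(s):=\sum_{x\text{ balanced}}\sgn(x)\,e^{-\Lambda C(x,s)} .
\]

\begin{prop}\label{prop:size}
For every $\Lambda>0$, $F_\Lambda\in\cE(B^{7m+27})$.
\end{prop}

\begin{proof}
\emph{Interpolation.} By Vandermonde's determinant there exist reals $c_1,\dots,c_{2T-1}$ such that $\sum_qc_q\,q^{\beta}$ equals $1$ for $\beta=0$ and $0$ for all other integers $\beta$ with $|\beta|<T$. For $z\in\{1,\dots,2T-1\}^m$ put
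\begin{equation}\label{eq:Gz}
G_z(s):=\sum_{x}\sgn(x)\,z_1^{\beta_1(x)}\cdots z_m^{\beta_m(x)}\,e^{-\Lambda C(x,s)},
\end{equation}
where $x$ runs over \emph{all} labellings. Lemma~\ref{lem:forest}(3) gives
\begin{equation}\label{eq:interp}
F_\Lambda=\sum_zc_{z_1}\cdots c_{z_m}\,G_z .
\end{equation}

\emph{Factorization along the forest.} Fix $z$. The cost $C(x,s)$ is a sum of terms which are affine in $s$, and each term involves only one label, or only the labels of a vertex and its parent. The sign and the powers of the $z_i$ are products of factors involving one label each. So the summand in \eqref{eq:Gz} can be written as
\[
\prod_vg_v\big(x_v,x_{\operatorname{parent}(v)};s\big),
\]
where each $g_v$ has the form $ce^{as}$ for fixed labels. For a root the second argument is omitted, here and below. Starting at the leaves, define for each vertex $v$ and each possible label $\xi$ of its parent
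\[
\Psi_{v,\xi}(s):=\sum_{y}g_v(y,\xi;s)\prod_{w\text{ child of }v}\Psi_{w,y}(s),
\]
with $y$ running over the possible labels of $v$. By distributivity, $G_z=\Psi_{r_1}\cdots\Psi_{r_m}$.

\emph{Counting.} Suppose that $v$ has $\kappa$ possible labels and at most $q$ children, and that the functions $\Psi_{w,y}$ of all its children lie in $\cE(N)$. Then $\Psi_{v,\xi}\in\cE(8\kappa q^3N)$ by Lemma~\ref{lem:product}(2). Put
\[
A:=(8Bm^6)(8Bm^3)\le B^2m^{15} .
\]
By Lemma~\ref{lem:forest}(1),(2) and induction on $l$, we have $\Psi_{v,\xi}\in\cE(A^l)$ for every reader $v$ of index at most $lm$. Hence $\Psi_{r_i}\in\cE(8Tm^3A^m)$ and $G_z\in\cE(64m^6TA^m)$. By \eqref{eq:interp} and Lemma~\ref{lem:product}(1), $F_\Lambda\in\cE(N)$ with
\[
N=(2T)^m\cdot64m^6\,T\,A^m\le m^mB^{5m}\cdot m^{12}B^5\cdot B^{2m}m^{15m}=B^{7m+5}\,m^{16m+12} .
\]
Finally $m^{16m+12}\le m^{22m}\le B^{22}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:template}]
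By Proposition~\ref{prop:minimum}, $e^{\Lambda C(x^j,s_j)}F_\Lambda(s_j)\to(-1)^j$ as $\Lambda\to\infty$, for each of the finitely many $j$. So for large $\Lambda$ the function $F_\Lambda$ alternates at the $B^{m^2}$ points $s_j$. It lies in $\cE(B^{7m+27})$ by Proposition~\ref{prop:size}.
\end{proof}

\section{The compiler: brackets and cubic flows}\label{sec:compiler}

\subsection{Exponential flows}

For $a,c\in\Rr$ let $E_{a,c}$ be the time-one map of the equation $s'=ce^{as}$. Thus $E_{0,c}(s)=s+c$, and for $a\ne0$
\[
E_{a,c}(s)=s-\frac1a\log\big(1-ace^{as}\big)\qquad(ace^{as}<1).
\]
We have $E_{a,c}^{-1}=E_{a,-c}$, and $E_{a,c}(s)=s+ce^{as}+O(c^2)$ as $c\to0$.

\begin{defn}\label{defn:chain}
A \emph{chain} of length $N$ is a family of maps
\[
g_t=E_{a_N,c_Nt^{p_N}}\circ\dots\circ E_{a_1,c_1t^{p_1}}\qquad(a_i,c_i\in\Rr,\ p_i\in\mathbb N^+).
\]
The function $(t,s)\mapsto g_t(s)$ is real analytic near $\{0\}\times\Rr$, and $g_0=\id$. The chain \emph{generates} a function $f$ if, for some $p\in\mathbb N^+$,
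\[
g_t(s)=s+t^pu(t,s)
\]
with $u$ real analytic near $\{0\}\times\Rr$ and $u(0,\cdot)=f$.
\end{defn}

Inverting a chain, or replacing $t$ by a positive integer power of $t$, gives a chain of the same length. Under composition the lengths add. We write $[f_1,f_2]:=f_1f_2'-f_1'f_2$.

\begin{lem}\label{lem:bracket}
Let $f_1$ and $f_2$ be generated by chains of lengths $N_1$ and $N_2$. Then $f_1+f_2$ is generated by a chain of length $N_1+N_2$, and $[f_1,f_2]$ by a chain of length $2N_1+2N_2$.
\end{lem}

\begin{proof}
After replacing $t$ by suitable powers, the two chains have the form $g_t=\id+t^pu$ and $h_t=\id+t^pv$ with the same $p$, where $u(0,\cdot)=f_1$ and $v(0,\cdot)=f_2$. Taylor's formula gives
\[
h_t\circ g_t=\id+t^p(u+v)+t^{2p}u\,\partial_sv+O(t^{3p}),
\]
where $O(t^r)$ stands for $t^r$ times a function analytic near $\{0\}\times\Rr$. So $h_t\circ g_t$ generates $f_1+f_2$. Exchanging the two chains and subtracting, we get
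\[
h_t\circ g_t-g_t\circ h_t=t^{2p}[f_1,f_2]+O(t^{2p+1}).
\]
Compose on the right with $(g_t\circ h_t)^{-1}=\id+O(t)$. This shows that $h_t\circ g_t\circ h_t^{-1}\circ g_t^{-1}$ generates $[f_1,f_2]$.
\end{proof}

\begin{prop}\label{prop:chain}
Every $f\in\cE(N)$ is generated by a chain of length at most $N$.
\end{prop}

\begin{proof}
We use induction on $N$. The chain $E_{a,ct}$ generates $ce^{as}$, and sums are covered by Lemma~\ref{lem:bracket}. Let $f=f_1f_2$ with $f_i\in\cE(N_i)$ and $4N_1+4N_2\le N$. Since $[e^{-s}f_1,e^sf_2]=2f_1f_2+[f_1,f_2]$, we have
\[
f=\big[\tfrac12e^{-s}f_1,\,e^sf_2\big]+\big[-\tfrac12f_1,\,f_2\big].
\]
By Lemma~\ref{lem:product}(1), the entries of each bracket lie in $\cE(N_1)$ and $\cE(N_2)$. By the induction hypothesis and Lemma~\ref{lem:bracket}, each bracket is generated by a chain of length at most $2N_1+2N_2$, and their sum by a chain of length at most $N$.
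\end{proof}

\subsection{Replacing exponential flows by cubic flows}

For continuous, strictly increasing maps defined on open intervals, we write $f_\delta\to f$ if every compact subset of the domain of $f$ lies in the domain of $f_\delta$ for all small $\delta>0$, and $f_\delta$ tends to $f$ uniformly on it as $\delta\to0^+$. By uniform continuity on compact intervals, this convergence is preserved by composition and by inversion.

\begin{lem}\label{lem:cubic}
For all $a,c\in\Rr$ there exist words $W_\delta$ of length at most $5$ with $W_\delta\to E_{a,c}$.
\end{lem}

\begin{proof}
An increasing affine map $y\mapsto\kappa y+b$ is a word of length $1$. It is the time-one map of $y'=b$ if $\kappa=1$, and of $y'=\big(y-\frac b{1-\kappa}\big)\log\kappa$ otherwise. This settles the case $a=0$. Moreover $E_{a,c}(s)=-E_{-a,-c}(-s)$, and replacing each letter $\phi(y)$ of a word by $-\phi(-y)$ conjugates the word by $y\mapsto-y$. So we may assume $a>0$.

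Let $\phi(y):=y^2(1-y)$. The function
\[
\Phi(y):=\log\frac y{1-y}-\frac1y
\]
is an increasing diffeomorphism of $(0,1)$ onto $\Rr$ with $\Phi'=1/\phi$. For $\tau\in\Rr$, the time-one map of $y'=\tau\phi(y)$ is therefore $y\mapsto\Phi^{-1}(\Phi(y)+\tau)$ on $(0,1)$. For $0<\delta<\frac12$ put
\[
\alpha_\delta(s):=\Phi(\delta+\delta^2s)-\Phi(\delta),\qquad\gamma_\delta(w):=\Phi(1+\delta w)-\Phi(1-\delta).
\]
Then $\alpha_\delta(0)=\gamma_\delta(-1)=0$, and
\[
\alpha_\delta'(s)=\frac1{(1+\delta s)^2(1-\delta-\delta^2s)},\qquad\gamma_\delta'(w)=-\frac1{w(1+\delta w)^2}.
\]
Hence $\alpha_\delta\to\id$ on $\Rr$ and $\gamma_\delta(w)\to-\log(-w)$ on $(-\infty,0)$. It follows that
\[
M_\delta:=\gamma_\delta^{-1}\circ\alpha_\delta\to M,\qquad M(s):=-e^{-s} .
\]
With $\tau:=\Phi(1-\delta)-\Phi(\delta)$, the equation $w=M_\delta(s)$ reads
\[
1+\delta w=\Phi^{-1}\big(\Phi(\delta+\delta^2s)+\tau\big).
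\]
So each of $M_\delta$ and $M_\delta^{-1}$ is the time-one map of a cubic equation, preceded and followed by an increasing affine map. Now
\[
E_{a,c}(s)=\frac1a\,M^{-1}\big(M(as)+ac\big).
\]
Replace $M$ by $M_\delta$ in this formula and merge adjacent affine maps. The resulting maps converge to $E_{a,c}$, and they are restrictions of words of length $5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compiler}]
By Proposition~\ref{prop:chain}, $F$ is generated by a chain $g_t$ of length at most $N$. Fix $t>0$ so small that, for every $j$, $g_t(s_j)-s_j$ is defined and has the sign of $F(s_j)$. Replace each factor of $g_t$ by the word given by Lemma~\ref{lem:cubic}. This produces words of length at most $5N$ which converge to $g_t$ as $\delta\to0^+$. For small $\delta$ they satisfy the same $Z+1$ strict inequalities.
\end{proof}

\section{The host: slow lines, return map, limit cycles}\label{sec:host}

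\subsection{The field}

\begin{setup}\label{setup:host}
Let $W=(\phi_1,\dots,\phi_n)$ and $s_0<\dots<s_Z$ be as in Theorem~\ref{thm:host}. Then $n\ge1$, and $I:=[s_0,s_Z]$ lies in the domain of $W$. For $s\in I$ let $y_1,\dots,y_n:[0,1]\to\Rr$ be the solutions of
\[
y_i'=\phi_i(y_i),\qquad y_1(0)=s,\qquad y_{i+1}(0)=y_i(1),
\]
so that $y_n(1)=W(s)$. The values of all these solutions, for all $s\in I$, form a compact set. We may replace each $\phi_i(y)$ by $\phi_i(y-b)$ and each $s_j$ by $s_j+b$ with $b$ large. So we assume that this set lies in $[2,R]$ for some $R$.
\end{setup}

\begin{cons}\label{cons:field}
Let $\delta>0$ and $\eta\in\Rr$. On the $(x,y)$-plane put $h:=x^2+y^2$ and, for $1\le i\le n$,
\[
\theta_i:=\frac{(2i-1)\pi}{2n},\qquad Q_i:=(y\cos\theta_i-x\sin\theta_i)^2+\delta^2(x\cos\theta_i+y\sin\theta_i)^2 .
\]
Define
\[
V:=\prod_{i=1}^nQ_i,\qquad U:=\eta V+\frac\delta{2\pi}\sum_{i=1}^n\phi_i(h)\prod_{k\ne i}Q_k,\qquad X_{\delta,\eta}:=(-yV+xU,\ xV+yU).
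\]
\end{cons}

Since $\deg V=2n$ and $\deg U\le2n+4$, the field $X_{\delta,\eta}$ has degree at most $2n+5$. Away from the origin, its polar angle $\theta$ and squared radius $h$ satisfy $\dot\theta=V>0$ and $\dot h=2hU$. Hence the origin is the only equilibrium, and the other orbits are described by the Abel equation
\begin{equation}\label{eq:abel}
\frac{dh}{d\theta}=2\eta h+\sum_{i=1}^nK_\delta(\theta-\theta_i)\,\phi_i(h),\qquad K_\delta(\theta):=\frac1\pi\cdot\frac\delta{\sin^2\theta+\delta^2\cos^2\theta},
\end{equation}
in the region $h>0$. The kernel $K_\delta$ is positive and $\pi$-periodic. On $(-\frac\pi2,\frac\pi2)$ it has the primitive $\frac1\pi\arctan(\delta^{-1}\tan\theta)$, so its integral over a period is $1$.

\subsection{The return map}

\begin{lem}\label{lem:return}
Let $\eta=0$. For all small $\delta>0$ and all $s\in I$, the solution of \eqref{eq:abel} with $h(0)=s$ exists on $[0,\pi]$ and has values in $[1,R+1]$. Moreover $h(\pi)=W(s)+O(\delta)$, uniformly in $s\in I$.
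\end{lem}

\begin{proof}
All implied constants depend only on $W$ and $R$. Let $J_i:=[(i-1)\pi/n,\,i\pi/n]$. If $\theta\in J_i$ and $k\ne i$, then $\theta-\theta_k$ has distance at least $\pi/(2n)$ from $\pi\mathbb Z$, so $K_\delta(\theta-\theta_k)=O(\delta)$. Therefore
\[
t_i(\theta):=\int_{(i-1)\pi/n}^{\theta}K_\delta(\vartheta-\theta_i)\,d\vartheta
\]
increases on $J_i$ from $0$ to a value which is at most $1$ and equals $1-O(\delta)$. The function $\bar h_i:=y_i\circ t_i$ has values in $[2,R]$ and solves $\bar h_i'=K_\delta(\theta-\theta_i)\phi_i(\bar h_i)$ on $J_i$. It starts at $y_i(0)$ and ends at $y_i(1)+O(\delta)$.

Let $L$ bound all $|\phi_i|$ and $|\phi_i'|$ on $[1,R+1]$. As long as $h$ stays in this interval, we have on $J_i$
\[
|(h-\bar h_i)'|\le L\,K_\delta(\theta-\theta_i)\,|h-\bar h_i|+O(\delta).
\]
By Gronwall's inequality, $|h-\bar h_i|\le e^L(\Delta_i+O(\delta))$ there, where $\Delta_i$ is the value of $|h-\bar h_i|$ at the left end of $J_i$. Since $\Delta_1=0$ and $y_{i+1}(0)=y_i(1)$, induction on $i$ gives $|h-\bar h_i|=O(\delta)$ on every $J_i$. For small $\delta$ this prevents $h$ from reaching $1$ or $R+1$. Hence $h$ exists on $[0,\pi]$, and $h(\pi)=y_n(1)+O(\delta)$.
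\end{proof}

\subsection{Hyperbolic limit cycles}

\begin{proof}[Proof of Theorem~\ref{thm:host}]
Let $P(s,\eta)$ denote the value at $\theta=\pi$ of the solution of \eqref{eq:abel} with $h(0)=s$. By Lemma~\ref{lem:return} we can fix $\delta>0$ such that $P(\cdot,0)-\id$ alternates at $s_0,\dots,s_Z$ and the solutions starting in $I$ with $\eta=0$ stay in $[1,R+1]$ on $[0,\pi]$. By smooth dependence on parameters there exists $\eta_0>0$ such that, for $|\eta|<\eta_0$, the solutions starting in $I$ exist and are positive on $[0,\pi]$, the function $P$ is smooth, and $P(\cdot,\eta)-\id$ alternates at the same points. For each such $\eta$, the map $P(\cdot,\eta)$ has a fixed point in each of the $Z$ intervals $(s_{j-1},s_j)$.

\emph{Choice of $\eta$.} Let $b(\theta)$ be the derivative with respect to $h$ of the right-hand side of \eqref{eq:abel}, evaluated along the solution. The variational equations give
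\[
\partial_sP=\exp\int_0^\pi b>0,\qquad\partial_\eta P=\int_0^\pi2h(\theta)\exp\Big(\int_\theta^\pi b\Big)\,d\theta>0 .
\]
By the second inequality and the implicit function theorem, the solutions of $P(s,\eta)=s$ in $(s_0,s_Z)\times(-\eta_0,\eta_0)$ form the graph $\eta=\psi(s)$ of a smooth function on an open subset of $(s_0,s_Z)$, and
\[
\psi'=\frac{1-\partial_sP}{\partial_\eta P}.
\]
By Sard's theorem, $\psi$ has a regular value $\eta\in(-\eta_0,\eta_0)$. For this $\eta$, every fixed point $p\in(s_0,s_Z)$ of $P(\cdot,\eta)$ satisfies $\partial_sP(p,\eta)\ne1$.

\emph{The cycles.} Equation \eqref{eq:abel} is $\pi$-periodic, so the solution $h$ starting at such a fixed point $p$ is positive and $\pi$-periodic. The curve $x^2+y^2=h(\theta)$ is then a periodic orbit of $X_{\delta,\eta}$ which surrounds the origin. It meets the positive $x$-axis only at $x=\sqrt p$, so distinct fixed points give distinct orbits. In the coordinate $h$ on this half-axis, its Poincar\'e map near $p$ is the second iterate of $P(\cdot,\eta)$. The derivative of this map at $p$ is $\partial_sP(p,\eta)^2$, which differs from $1$ because $\partial_sP(p,\eta)$ is positive and differs from $1$. Thus $X_{\delta,\eta}$ has at least $Z$ hyperbolic limit cycles around its only equilibrium.
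\end{proof}

\begin{thebibliography}{KPTT15}

\bibitem[Abe26]{Abe26} \emph{A polynomial bound for the zeros of Abelian integrals}, preprint, arXiv:2612.22725.

\bibitem[Bar89]{Bar89} D.~A. Barrington, \emph{Bounded-width polynomial-size branching programs recognize exactly those languages in $NC^1$}, J. Comput. System Sci. \textbf{38} (1989), 150--164.

\bibitem[BC92]{BC92} M.~Ben-Or and R.~Cleve, \emph{Computing algebraic formulas using a constant number of registers}, SIAM J. Comput. \textbf{21} (1992), 54--58.

\bibitem[BCK+14]{BCK14} H.~Buhrman, R.~Cleve, M.~Kouck\'y, B.~Loff and F.~Speelman, \emph{Computing with a full memory: catalytic space}, Proc. 46th ACM Symposium on Theory of Computing (2014), 857--866.

\bibitem[Car83]{Car83} P.~J. Carstensen, \emph{The complexity of some problems in parametric linear and combinatorial programming}, Ph.D. thesis, University of Michigan, 1983.

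\bibitem[CL95]{CL95} C.~J. Christopher and N.~G. Lloyd, \emph{Polynomial systems: a lower bound for the Hilbert numbers}, Proc. Roy. Soc. London Ser. A \textbf{450} (1995), 219--224.

\bibitem[DMT25]{DMT25} P.~De Maesschalck and J.~Torregrosa, \emph{Limit cycles and critical periods with non-hyperbolic slow-fast systems}, J. Differential Equations \textbf{433} (2025), 113307.

\bibitem[Gas24]{Gas24} A.~Gasull, \emph{From Abel's differential equations to Hilbert's 16th problem}, S\~ao Paulo J. Math. Sci. \textbf{18} (2024), 1342--1379.

\bibitem[GPT08]{GPT08} A.~Gasull, R.~Prohens and J.~Torregrosa, \emph{Bifurcation of limit cycles from a polynomial non-global center}, J. Dynam. Differential Equations \textbf{20} (2008), 945--960.

\bibitem[HL12]{HL12} M.~Han and J.~Li, \emph{Lower bounds for the Hilbert number of polynomial systems}, J. Differential Equations \textbf{252} (2012), 3278--3304.

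\bibitem[Hil02]{Hil02} D.~Hilbert, \emph{Mathematical problems}, Bull. Amer. Math. Soc. \textbf{8} (1902), 437--479.

\bibitem[Hru20]{Hru20} P.~Hrube\v s, \emph{On the distribution of runners on a circle}, European J. Combin. \textbf{89} (2020), 103137.

\bibitem[Ily02]{Ily02} Yu.~Ilyashenko, \emph{Centennial history of Hilbert's 16th problem}, Bull. Amer. Math. Soc. (N.S.) \textbf{39} (2002), 301--354.

\bibitem[IS00]{IS00} I.~Itenberg and E.~Shustin, \emph{Singular points and limit cycles of planar polynomial vector fields}, Duke Math. J. \textbf{102} (2000), 1--37.

\bibitem[Koi11]{Koi11} P.~Koiran, \emph{Shallow circuits with high-powered inputs}, Proc. 2nd Symposium on Innovations in Computer Science (2011), 309--320.

\bibitem[KPTT15]{KPTT15} P.~Koiran, N.~Portier, S.~Tavenas and S.~Thomass\'e, \emph{A $\tau$-conjecture for Newton polygons}, Found. Comput. Math. \textbf{15} (2015), 185--197.

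\bibitem[LQS26]{LQS26} J.~Liu, C.~Qin and X.~Sun, \emph{A power lower bound for the Hilbert numbers of planar polynomial vector fields}, preprint, arXiv:2611.37789.

\bibitem[Llo88]{Llo88} N.~G. Lloyd, \emph{Limit cycles of polynomial systems---some recent developments}, New Directions in Dynamical Systems, London Math. Soc. Lecture Note Ser. 127, Cambridge Univ. Press, 1988, 192--234.

\bibitem[Lun26]{Lun26} E.~Lundberg, \emph{A quartic lower bound for the Hilbert number}, preprint, arXiv:2612.01169.

\bibitem[MS01]{MS01} K.~Mulmuley and P.~Shah, \emph{A lower bound for the shortest path problem}, J. Comput. System Sci. \textbf{63} (2001), 253--267.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Uniform bounds for planar polynomial limit cycles}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem[QS26]{QS26} C.~Qin and X.~Sun, \emph{Hierarchical Melnikov realization: logarithmic factor improvement to Hilbert number lower bounds}, preprint, arXiv:2610.12218.

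\bibitem[SW01]{SW01} A.~Shpilka and A.~Wigderson, \emph{Depth-3 arithmetic circuits over fields of characteristic zero}, Comput. Complexity \textbf{10} (2001), 1--27.

\bibitem[Sma98]{Sma98} S.~Smale, \emph{Mathematical problems for the next century}, Math. Intelligencer \textbf{20} (1998), no.~2, 7--15.

\bibitem[Tau26]{Tau26} \emph{A disproof of the $\tau$-conjecture for Newton polygons}, preprint, arXiv:2612.49731.

\end{thebibliography}

\end{document}
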